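\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}

\title[Segre varieties with at least twelve factors]{Balanced Segre varieties with at least twelve factors\\ are not defective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Abo--Ottaviani--Peterson conjecture on secant varieties of Segre varieties for all products of at least twelve projective spaces, of arbitrary dimensions. A degeneration reduces the problem to the cohomology of a tensor product of semistable bundles on an elliptic curve.
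\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} of a complex tensor is the least number of decomposable tensors that add up to it. Counting parameters predicts the rank of a general tensor and the dimension of the set of tensors of each smaller rank. Deciding when this prediction is correct is an old problem of projective geometry and of algebraic complexity. The known results include:
\begin{enumerate}
\item[1.] several families with \emph{three factors}, among them the cubical formats, by Strassen \cite{Str} and Lickteig \cite{Lic};
\item[2.] \emph{products of lines}, by Catalisano, Geramita and Gimigliano \cite{CGG11};
\item[3.] \emph{unbalanced formats} \cite{CGG08,AOP}, and small formats, checked by computer \cite{AOP,COV};
\item[4.] \emph{arbitrary formats}, for ranks outside an interval around the predicted generic rank, by Blomenhofer and Casarotti \cite{BC}. The length of this interval is about twice the dimension of the Segre variety.
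\end{enumerate}
The analogous problem is solved for Veronese varieties \cite{AH} and for Segre--Veronese varieties with all degrees at least three \cite{ABGO}.

\begin{question}
For which formats is the parameter count correct for every rank?
\end{question}

Let $n_0\ge n_1\ge\dots\ge n_r\ge2$. The \textbf{Segre variety} $X=\PP^{n_0-1}\times\dots\times\PP^{n_r-1}$ parametrizes decomposable tensors. Its \textbf{$s$-th secant variety} $\sigma_s(X)$ is the closure of the set of tensors of rank at most $s$. We call $X$ \textbf{defective} if the equality
\begin{equation}\label{expected}
\dim\sigma_s(X)=\min\Big\{\prod_{i=0}^r n_i,\ s\Big(1+\sum_{i=0}^r(n_i-1)\Big)\Big\}-1
\end{equation}
fails for some $s$, and \textbf{balanced} if
\[
n_0\le n_1\cdots n_r-\sum_{i=1}^r(n_i-1)+1 .
\]
Unbalanced Segre varieties with at least three factors are defective \cite{CGG08,AOP}. Abo, Ottaviani and Peterson \cite{AOP} proposed that the only other defective formats with at least three factors are $(4,4,3)$, $(n,n,3)$ with $n$ odd, and $(n,n,2,2)$.

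\begin{mainthm}
A Segre variety with at least twelve factors is defective if and only if it is unbalanced. In the balanced case the rank of a general tensor is
\[
\left\lceil\frac{n_0\cdots n_r}{1+\sum_{i=0}^r(n_i-1)}\right\rceil .
\]
\end{mainthm}

The sizes of the factors are unrestricted, and the argument below uses no computer. We do not settle the conjecture for fewer than twelve factors.

Splitting a factor, as in \cite{AOP}, gives exact results only under divisibility conditions. To remove these conditions we let some of the points approach an elliptic curve, where semistable bundles of every slope are available. We also use the stationarity argument of \cite{Adl,BC} and tangent spaces at coordinate points, as in \cite{CGG02,Dra}. Moving points towards an elliptic curve and degenerating theta functions to monomials are also steps in the proof of Nagata's conjecture \cite{OAI}.

\subsection*{Structure of the paper}
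Section \ref{tools} contains the general tools. In Section \ref{lemmata} we construct the elliptic curve and the degeneration. The theorem is proved in Section \ref{result}.

\section{Secant varieties and vector bundles}\label{tools}

\subsection{Terracini's Lemma}
Put $A=\C^{n_0}$, $V_i=\C^{n_i}$ and $V=V_1\otimes\dots\otimes V_r$. Let $Y\subset\PP(V)$ be the Segre variety, so that $X=\PP(A)\times Y$. Throughout,
\[
a=n_0,\qquad b=n_1,\qquad N=\dim V,\qquad \alpha=\dim Y,\qquad e=a+\alpha .
\]
Let $T_y\subset V$ be the affine tangent space at $y\in Y$. It has dimension $\alpha+1$. The affine tangent space to $X$ at $(x,y)$ is $A\otimes y+x\otimes T_y$, of dimension $e$.

Let $H_s\subset A^*\otimes V^*$ be the annihilator of the tangent spaces at $s$ general points of $X$. By Terracini's Lemma \cite{Ter}, $\dim\sigma_s(X)=aN-1-\dim H_s$. Thus \eqref{expected} is equivalent to
\begin{equation}\label{goal}
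\dim H_s=\max\{0,\ aN-se\}.
\end{equation}
By semicontinuity it is enough to attain this value at one configuration. We often use that a general point of $Y$ imposes a nontrivial condition on any nonzero subspace of $V^*$.

Fix a basis of each $V_i$, indexed by $0,\dots,n_i-1$. We call the resulting basis vectors of $V$ \emph{cells}. The \emph{distance} between two cells is the number of indices in which they differ. The tangent space at a cell is spanned by its \emph{star}, the set of cells at distance at most one.

\subsection{Subspaces meeting all tangent spaces}
For $\Omega\subset V$, let $\pi_i(\Omega)$ be the least dimension of a subspace $\Pi\subset\bigotimes_{j\ne i}V_j$ with $\Omega\subset V_i\otimes\Pi$.

\begin{lemma}\label{borel}
Let $\Omega\subset\Omega'\subsetneq V$, and suppose $\dim(\Omega'\cap T_y)\ge u$ for general $y$. Then there are integers $0\le u_i<n_i$ with sum $u$ such that
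\[
\dim\Omega'-\dim\Omega\ \ge\ N-\prod_i(n_i-u_i)-\min\Big\{\dim\Omega,\ \sum_iu_i\pi_i(\Omega)\Big\}.
\]
\end{lemma}

\begin{proof}
The hypothesis holds for all $y$. It persists on the closure of the $\prod GL(V_i)$-orbit of the pair $(\Omega,\Omega')$, and the $\pi_i$ can only drop there. By Borel's fixed point theorem we may assume that both spaces are spanned by sets of cells that are closed under lowering indices.

The cell $y=(n_1-1,\dots,n_r-1)$ is not in $\Omega'$, but at least $u$ cells of its star are. Choose $u$ of them, of which $u_i$ lie in direction $i$. Then $\Omega'$ contains every cell whose $i$-th index is less than $u_i$ for some $i$. There are $N-\prod(n_i-u_i)$ such cells, and at most $\sum u_i\pi_i(\Omega)$ of them lie in $\Omega$.
\end{proof}

The next lemma is a relative form of the argument of \cite{Adl,BC}.

\begin{lemma}\label{stationary}
Suppose that $\Omega+T_{y_1}+\dots+T_{y_q}$ is not direct for general $y_j$. Then there are $1\le u\le\alpha+1$ and $\Omega'\supset\Omega$ such that $\dim(\Omega'\cap T_y)=u$ for general $y$, and
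\[
\dim\Omega'-\dim\Omega\le qu+u(u-3)/2 .
\]
\end{lemma}

\begin{proof}
Let $W_j=\Omega+T_{y_1}+\dots+T_{y_j}$ and $c_j=\dim W_j-\dim W_{j-1}$. The sequence $c_j$ is nonincreasing and $c_q\le\alpha$. Let $i\ge q$ be least with $c_i=c_{i+1}$, and put $u=\alpha+1-c_i$.

For general $y$, the $u$-dimensional space $K_y=T_y\cap W_{i-1}$ equals $T_y\cap W_i$. So it is symmetric in $y_1,\dots,y_i$ and independent of $y_i$, hence independent of all the $y_j$. Put $\Omega'=\Omega+\sum_yK_y\subset W_{i-1}$. Then $\Omega'\cap T_y=K_y$, and any $i$ general spaces $T_y/K_y$ are independent in $V/\Omega'$. Therefore
\[
\dim\Omega'-\dim\Omega=\sum_{j<i}(c_j-c_i)\le(q-1)u+\big(1+2+\dots+(u-1)\big).\qedhere
\]
\end{proof}

\subsection{Bundles on an elliptic curve}
Let $\Gamma$ be a complex elliptic curve. We use these consequences of Atiyah's classification \cite{Ati,Tu}.
\begin{itemize}
\item Semistable bundles exist in every rank and degree, and their tensor products are semistable.
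\item A semistable bundle of degree $d\neq0$ has $h^0=\max\{0,d\}$. Any nonzero bundle of degree $0$ has a nonzero section after a suitable twist of degree $0$.
\item A semistable bundle is stable exactly when its rank and degree are coprime. In that case the determinant identifies the moduli space, which is fine, with $\Gamma$.
\end{itemize}
For an integer $\mu$, call a bundle $\cP$ \emph{$\mu$-positive} if $H^1(\cP\otimes G^{-1})=0$ for every line bundle $G$ of degree $\mu$.

\begin{lemma}\label{sub}
Let $\cP$ be $\mu$-positive of rank $\rho$. Every semistable bundle of rank $\rho$ and slope less than $\mu$ is a subsheaf of $\cP$. If $\deg\cP-t\le\rho\mu$, the kernel of a general map $\cP\to\bigoplus_{i=1}^t\C_{z_i}$, with general $z_i$, is semistable.
\end{lemma}

\begin{proof}
We first show that $\cP$ contains $G_1\oplus\dots\oplus G_\rho$ for any pairwise non-isomorphic $G_j$ of degree $\mu$. Suppose the first $j-1$ summands are embedded, with saturation $\cP'$. Then $H^1(\cP'\otimes G_j^{-1})=0$, so every map $G_j\to\cP/\cP'$ lifts to $\cP$. The quotient $\cP/\cP'$ is $\mu$-positive, so its slope exceeds $\mu$, and a nonzero map exists.

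If $\cG$ is semistable of rank $\rho$ and slope less than $\mu$, then $\cG^*$ is $(-\mu)$-positive and contains $\bigoplus G_j^{-1}$. Hence $\cG\subset\bigoplus G_j\subset\cP$. So $\cP$ has a semistable subsheaf of rank $\rho$ in each degree at most $\rho\mu$. The last claim follows because semistability is open and the Quot scheme of quotients of length $t$ is irreducible.
\end{proof}

\begin{proposition}\label{tensor}
Let $\cP$ be $\mu$-positive of rank $\alpha$ and degree $D$. Suppose $t>a$, $t>\alpha/a+1$ and $D-t\le\alpha\mu$. Let $\cE\subset A^*\otimes\cO_\Gamma$ and $\cG\subset\cP$ be the kernels of general maps to $\bigoplus_{i=1}^t\C_{z_i}$, with the same general points $z_i$. Then
\[
h^0(\cE\otimes\cG)=\max\{0,\ aD-te\}.
\]
\end{proposition}

\begin{proof}
The trivial bundle is $(-1)$-positive, so $\cE$ and $\cG$ are semistable by Lemma \ref{sub}. Their tensor product has degree $aD-te$. It remains to treat the case where this degree is $0$, so that $\cG$ has slope $t/a$. Put $g=\gcd(a,t)$.

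Suppose $g=1$. Then $\cE^*$ is the stable bundle of rank $a$ with determinant $\det\cP\otimes\det\cG^{-1}$. So the vanishing of $H^0(\cE\otimes\cG)$ is an open condition on the subsheaf $\cG\subset\cP$. It holds if $\cG$ is semistable and $\cE^*$ is not one of its Jordan--H\"older factors. Since $t/a$ is not an integer, $t/a<\mu$. By Lemma \ref{sub} we may replace $\cG$ by $\cG\otimes\zeta$ for any $\zeta$ of degree $0$. This multiplies $\det\cE^*$ by $\zeta^{-\alpha}$ and the determinant of each factor by $\zeta^a$. A general $\zeta$ gives the vanishing.

Suppose $g\ge2$. Specialize $\cE$ to a direct sum of $g$ bundles $\cE_I$, each a general modification of $\cO^{a/g}$ at a set $I$ of $t/g$ of the points. Each $\cE_I$ is stable. If $H^0(\cE_I\otimes\cG)\ne0$ for general data, then $\cO(\sum_{i\in I}z_i)$ is the determinant of one of the $g\alpha/a$ Jordan--H\"older factors of $\cG$. By symmetry this holds for every $I$ of size $t/g$. These line bundles are distinct. As $2\le t/g\le t/2$, their number is at least $\binom t2\ge g(t-1)>g\alpha/a$, a contradiction.
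\end{proof}

\section{Lemmata}\label{lemmata}

In this section $r\ge11$ and $a\ge3$. Then $b\le\alpha\le r(a-1)$ and $e\ge2b$. With sums over $1\le i\le r$, put
\[
d_i=\min\{n_i,4\},\qquad \delta=\sum d_i,\qquad D_0=\alpha\delta-\sum n_id_i,\qquad \mu=\delta-6 .
\]
We have
\begin{equation}\label{surplus}
(\mu-1)e-D_0=\sum\big(d_i(a+n_i)-7(n_i-1)\big)-7a\ \ge\ 0 .
\end{equation}
Indeed, the $i$-th summand is $2a-3$, $3a-5$ or $4a-3n_i+7$ according as $n_i=2$, $n_i=3$ or $n_i\ge4$, and each of these is at least $a$.

\subsection{A closed walk on the cells}
For real numbers $\theta_i$, consider the closed walk
\[
v(\theta)=\big(\lfloor d_i(\theta-\theta_i)\rfloor\bmod d_i\big)_{i=1}^r,\qquad\theta\in\mathbb R/\mathbb Z .
\]
It makes $d_i$ steps in direction $i$. Choose the $\theta_i$ so that all $\delta$ steps occur at different times and, for each $d\in\{2,3,4\}$, the steps in the directions with $d_i=d$ are equally spaced.

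An open arc of length $1/4$ contains at least $\delta/4-3>2$ steps, all in different directions. So at least three other directions occur between two steps in the same direction. Any two vertices are joined by an arc of length at most $1/2$, and they differ exactly in the directions that occur on this arc.

Let $\Omega_0$ be the span of the stars of the vertices. Two stars meet only if their vertices are one or two steps apart. They then share $n_i$ cells, for a step in direction $i$, or two cells, respectively. Three consecutive stars share one cell. Hence
\[
\dim\Omega_0=\delta(\alpha+1)-\sum n_id_i-2\delta+\delta=D_0 .
\]

Fix a vertex $v_0$. Change two of its indices, avoiding the directions of the two steps before it and the two steps after it. The resulting cell has distance at least two from every vertex, so it is not in $\Omega_0$. There are at least $\binom{r-4}2\ge r-2$ such cells. Let $\Omega$ be the span of $\Omega_0$ and $r-2$ of them.

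\begin{lemma}\label{density}
Consider a product of $m\geq r-2$ of the factors of $Y$, of dimension $\alpha'$ and with $M$ cells. Then
\[
\alpha'\le mM/2^m,\qquad \alpha'+1\le(m+1)M/2^m,
\]
and the cells of $\Omega_0$ project to at most $m(m-1)M/2^{m-1}$ cells. In particular $D_0\le0.108N$, and the cells of $\Omega$ project to at most $0.185M$ cells if $m=r-1$, and to at most $0.3M$ cells if $m=r-2$.
\end{lemma}

\begin{proof}
The first two ratios to $M$ are nonincreasing in each $n_i$, so they are largest when all $n_i=2$.

Let the projected walk have $\delta'$ steps. Consecutive steps have different directions. Its vertices lie on at most $\delta'-d_i$ lines of direction $i$; counted along the walk, $d_i$ of these lines contain two vertices. So the projected stars contain at most
\[
\delta'+\sum_i\big((\delta'-d_i)(n_i-1)-d_i\big)=\sum_{i\ne j}d_j(n_i-1)
\]
cells. As a function of one $n_h$, this is $c_0+d_hc_1+(n_h-1)c_2$ with $c_0\ge c_2$. Its quotient by $n_h$ is at most $(c_0-c_2)/n_h+c_1+c_2$, with equality for $n_h=2$. So again the ratio to $M$ is largest when all $n_i=2$. The three resulting bounds decrease with $r$. For $r=11$ they are $220/2048$, $189/1024$ and $153/512$.
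\end{proof}

\subsection{Adding general tangent spaces}

\begin{proposition}\label{independent}
If $qe\le N-D_0$, then $\Omega+T_{y_1}+\dots+T_{y_q}$ is direct for general $y_j$.
\end{proposition}

\begin{proof}
\textsc{Case $q\le2rb$.} Write $Y=\PP(V_1)\times Z$ and $c=N/b$. Then $\Omega\subset V_1\otimes\Omega_Z$, where $\Omega_Z$ is spanned by the projected cells. Specialize the first components of the $y_j$ to basis vectors, using each at most $2r$ times. The problem splits into $b$ layers. In each layer we must show that $\Omega_Z$, $p\le2r$ general tangent spaces of $Z$, and $q-p$ general points are independent.

Let $W$ be the sum of $\Omega_Z$ and fewer than $2r$ tangent spaces. For each factor $i$ of $Z$, Lemma \ref{density} gives
\[
\pi_i(W)\le\Big(0.3+\frac{2r(r-1)}{2^{r-2}}\Big)\frac c{n_i}<\frac c{n_i}.
\]
By Lemma \ref{borel}, applied on $Z$ to the pair $(W,W)$ with $u=1$, a general tangent space meets $W$ trivially. So the tangent spaces can be added one at a time. There is room for the points, because $q\le N/e\le c/2$ and
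\[
\dim\Omega_Z+2r\dim Z+q\le(0.185+0.215+0.5)c<c .
\]

\smallskip
\textsc{Case $q>2rb$.} Now $N>2rbe$. Suppose that the sum is not direct, and take $u$ and $\Omega'$ from Lemma \ref{stationary}. If $u\le\alpha$, take the $u_i$ from Lemma \ref{borel} and put
\[
\lambda=\sum u_i/n_i\ge u/b,\qquad \Lambda=\prod(1-u_i/n_i)\le\exp(-\lambda).
\]
If $u=\alpha+1$, then $\Omega'=V$, and we put $\lambda=\infty$ and $\Lambda=0$. In both cases
\begin{equation}\label{bad}
N(1-\Lambda)\le\min\{D_0+r,\ 0.185\lambda N\}+qu+u(u-3)/2 .
\end{equation}

If $\lambda\le3/4$, the left side is at least $0.703\lambda N$. Also $qu\le\lambda N/2$ and $u^2/2\le\lambda N/(8r)$, so the right side is at most $0.697\lambda N$. This is impossible.

So $\lambda>3/4$. Put $\kappa=1-u/e$, and note that $\kappa\ge(a-1)/e\ge1/(r+2)$. Hence $r/N\le r(r+2)\kappa/2^r\le0.07\kappa$. Since $qu\le(N-D_0)(1-\kappa)$ and $D_0\le 0.108N$, inequality \eqref{bad} implies
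\begin{equation}\label{bad2}
0.82\,\kappa\le\Lambda+\frac{u(u-3)}{2N}.
\end{equation}
Let $w=\max\{3/4,u/b\}$, so that $\Lambda\le\exp(-w)$. As $b\le\frac32(a-1)$, we have
\[
\frac{u^2}{2N}\le\frac{w^2b}{4re}\le0.035\,w^2\kappa .
\]
If $u\le\alpha$ then $e\ge b+\max\{b,u\}$. It follows, also when $\Lambda=0$, that $\Lambda/\kappa$ is at most $\exp(-w)/(1-w/2)$ for $w\le1$, and at most $(1+w)\exp(-w)$ for $w\ge1$. We now bound the right side of \eqref{bad2}.
\begin{itemize}
\item If $w\le1$, it is at most $(0.76+0.035)\kappa$.
\item If $1\le w\le4$, it is at most $0.78\kappa$, since $(1+w)\exp(-w)+0.035w^2$ is convex on this interval and less than $0.78$ at both ends.
\item If $w>4$, then $\Lambda\le0.092\kappa$ and $\beta=\alpha/(b-1)$ lies in $[4,r]$. We have $\kappa\ge(b-1)/(b+\alpha)$, and Lemma \ref{density} gives $N\ge b(\beta-1)(b-1)2^{r-1}/(r-1)$. Thus
\[
\frac{u(u-3)}{2N\kappa}\le\frac{\alpha^2}{2N\kappa}\le\frac{\beta^2(\beta+1)(r-1)}{2^r(\beta-1)}\le\frac{r^2(r+1)}{2^r}\le0.71 .
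\]
\end{itemize}
Each case contradicts \eqref{bad2}.
\end{proof}

\subsection{The elliptic curve}
Let $\iota_i:\Gamma\to\PP^{d_i-1}\subset\PP(V_i)$ be given by a complete linear system $|M_i|$ of degree $d_i$. Compose each $\iota_i$ with a general translation $\tau_i$. The product is an immersion $\iota:\Gamma\to Y$. Put $L=\iota^*\cO_Y(1)$, and let $\cN$ be the conormal bundle of $\iota$ tensored with $L$. Then
\[
\deg L=\delta,\qquad\operatorname{rk}\cN=\alpha-1,\qquad\deg\cN=D_0-\delta .
\]
Fix $P\in\Gamma$ and a general tangent vector $\xi$ to $Y$ at $\iota(P)$. Let $\cN_\xi\subset\cN$ be the subsheaf of colength one whose sections annihilate $\xi$ at $P$.

\begin{lemma}\label{positive}
The bundle $\cN_\xi$ is $\mu$-positive.
\end{lemma}

\begin{proof}
Let $F$ be a line bundle of degree $6$, and let $E_i$ be the pullback of the cotangent bundle of $\PP(V_i)$. On an elliptic curve, multiplication of sections is surjective when one degree is at least $2$ and the other at least $3$ \cite{Mum}. This applies to $M_i$ and $F\otimes M_i^{-1}$, so the Euler sequence gives $H^1(E_i\otimes F)=0$. After trivializing the canonical bundle of $\Gamma$, we must therefore show that
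\begin{equation}\label{onto}
\bigoplus_iH^0(E_i\otimes F)\longrightarrow H^0(F)\oplus F|_P
\end{equation}
is surjective for every $F$. Its two components are pullback of differentials and contraction with $\xi=(\xi_i)$.

Fix $F$. The part of $E_i\otimes F$ coming from $\PP^{d_i-1}$ has $d_i(6-d_i)-6>0$ sections. They inject into $H^0(F)$, because the kernel sheaf is $0$, $F\otimes M_i^{-3}$ or $(F\otimes M_i^{-2})^{\oplus2}$ for $d_i=2,3,4$. As $\tau_i$ varies, their images span a nonzero subspace invariant under the theta group of $F$. That group acts irreducibly, so they span $H^0(F)$. In particular the sections do not all vanish at $P$. Varying $\xi_i$ as well, we see that the images of the $i$-th summand span the seven-dimensional target of \eqref{onto}.

Add the summands one at a time. While the partial image is a proper subspace, failure to enlarge it is a proper closed condition on the next pair $(\tau_i,\xi_i)$. If \eqref{onto} is not surjective, this failure occurs at least $r-6$ times. So the bad parameters have codimension at least $r-6\ge2$. Since $F$ varies in a curve, general parameters work for all $F$.
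\end{proof}

Let $T_\Gamma$ be the span of the spaces $T_{\iota(z)}$, $z\in\Gamma$. By Lemma \ref{positive}, $H^1(\cN)=0$. Hence $\dim T_\Gamma\le h^0(L)+h^0(\cN)=D_0$.

\begin{lemma}\label{germ}
Suppose $qe\le N-D_0$. The curve $\Gamma$, the maps $\iota_i$ and the point $P$ can be chosen so that, for general $y_j$, the space
\[
W=(T_\Gamma+T_{y_1}+\dots+T_{y_q})^\perp\subset V^*
\]
has dimension $N-D_0-q(\alpha+1)$ and has the following property. If $2\le K\le\dim W+1$, then vanishing to order at least $K+1$ on a general curve germ $\gamma$ at $\iota(P)$ imposes $K-1$ conditions on $W$.
\end{lemma}

\begin{proof}
\textsc{Step 1.} Take $\Gamma=\C^*/\varepsilon^{\mathbb Z}$ with $0<\varepsilon<1$. Give $\iota_i$ the coordinates $\vartheta_{d_i,j}(z\varepsilon^{-\theta_i})$, $0\le j<d_i$, where
\[
\vartheta_{d,j}(z)=\sum_{n\equiv j\ (\mathrm{mod}\ d)}\varepsilon^{n(n+1)/(2d)}z^{-n}.
\]
At $z=\varepsilon^\theta$ with $d\theta\notin\mathbb Z$, the dominant term has $n=\lfloor d\theta\rfloor$. So, as $\varepsilon\to0$, every vertex $v(\theta)$ is a limit of points of the curve. Let $P$ tend to $v_0$.

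The second osculating space of $Y$ at $v_0$ contains all cells at distance two. By Proposition \ref{independent} and semicontinuity, for small $\varepsilon$ the space $W^\perp$ has dimension at least $D_0+q(\alpha+1)$. Its sum with the second osculating space at $\iota(P)$ has dimension at least $D_0+q(\alpha+1)+r-2$. Both inequalities persist for general translations $\tau_i$, and the first is then an equality. So $W$ has the stated dimension, and its $2$-jets at $\iota(P)$ span a space of dimension at least $r-2$.

\smallskip
\textsc{Step 2.} Let $W^j\subset W$ consist of the forms of order at least $j$ on $\gamma$, so that $W^2=W$. Suppose $W^j=W^{j+1}$ for general $\gamma$, with $2\le j\le K$ minimal. This subspace has codimension $j-2$ and is nonzero.

Work in a standard affine chart of $Y$, and vary $\gamma(\tau)$ to first order by $\tau^h\nu$, where $h\ge1$ and $\nu$ is a vector. As $\gamma$ is general, each $f\in W^{j+1}$ deforms with it. Its derivative $\dot f\in W$ satisfies
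\[
\dot f(\gamma(\tau))+\tau^h\,\partial_\nu f(\gamma(\tau))=O(\tau^{j+1}).
\]
If $\partial_\nu f(\gamma)$ had order less than $j$, a suitable $h$ would give $\dot f$ order exactly $j$, which is excluded. Hence $\dot f\in W^{j+1}$ for all $h$ and $\nu$, so $W^{j+1}$ does not depend on $\gamma$. Its elements therefore have multiplicity at least $j+1\geq3$ at $\iota(P)$. They are polynomials of degree at most $r$, so $j+1\le r$. The $2$-jets of $W$ then span a space of dimension at most $j-2\le r-3$, contrary to Step 1.
\end{proof}

\subsection{Degeneration to a scroll}
Fix $K\ge2$ and a general germ $\gamma$ at $\iota(P)$, with tangent vector $\xi$. The bundle
\[
\cP=L(KP)\oplus\cN_\xi
\]
is $\mu$-positive of rank $\alpha$, and $h^0(\cP)=\deg\cP=D_0+K-1$.

Let $\Delta$ be a small disc with coordinate $\eta$, and let $\mathcal C$ be the blow-up of $\Gamma\times\Delta$ at $(P,0)$. Map its central fibre $\Gamma\cup R$ to $Y$ by $\iota$ on $\Gamma$, and on $R\cong\PP^1$ by a rational curve with the same $K$-jet as $\gamma$. The pullback of the tangent bundle of $Y$ has no $H^1$ on $\Gamma$ and is globally generated on $R$, so it has no $H^1$ on $\Gamma\cup R$. After shrinking $\Delta$, the map therefore extends to $\varphi:\mathcal C\to Y$.

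Near a point of $\Gamma\setminus\{P\}$, choose a standard affine chart of $Y$ and a hyperplane complementary to the tangent line of the curve. For $\nu$ in this hyperplane put
\[
\Phi_\eta(z,\nu)=\varphi(z,\eta)+\eta^K\nu .
\]
For small $\eta\ne0$ this is a local parametrization of $Y$.

\begin{lemma}\label{limit}
Let $U\subset V^*$ have dimension $D_0+K-1$. Suppose that no nonzero form of $U$ vanishes both on $T_\Gamma$ and to order at least $K+1$ on $\gamma$. Then $U$ has a basis $f_j$, meromorphic in $\eta$, such that in each of these charts
\[
\lim_{\eta\to0}f_j\circ\Phi_\eta=g_j(z)+\psi_j(z)\cdot\nu,
\]
where the pairs $(g_j,\psi_j)$ form a basis of $H^0(\cP)$.
\end{lemma}

\begin{proof}
Let $f_\eta\in U$ be holomorphic in $\eta$, with $f_0\ne0$. Let $k$ be the order of $\varphi^*f_\eta$ along the component $\Gamma$. Since $\eta$ has divisor $\Gamma+R$, for $j\le k$ the section $\eta^{-j}\varphi^*f_\eta$ restricts on $\Gamma$ to a section of $L(jP)$. Restriction to $R$ shows that $f_0$ has order at least $\min\{k,K+1\}$ on $\gamma$. Moreover,
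\[
f_\eta\circ\Phi_\eta=f_\eta\circ\varphi+\eta^K\,df_0(\iota(z))\cdot\nu+O(\eta^{K+1}).
\]

If $k<K$, the leading term is given by a nonzero pair $(g,0)\in H^0(\cP)$. If $k\ge K$, the coefficient of $\eta^K$ is given by $(g,df_0|_\Gamma)$, which lies in $H^0(\cP)$ because $K\ge2$. This pair is nonzero: otherwise $k\ge K+1$ and $f_0$ vanishes on $T_\Gamma$, against the hypothesis.

Consider the meromorphic families $f_\eta\in U$ for which $f_\eta\circ\Phi_\eta$ is holomorphic at $\eta=0$. They form a lattice between $U\otimes\C\{\eta\}$ and $\eta^{-K}U\otimes\C\{\eta\}$. We have shown that its reduction modulo $\eta$ injects into $H^0(\cP)$. The dimensions agree, so any basis of the lattice will do.
\end{proof}

\section{Main result}\label{result}

\begin{remark}[Strategy of the proof]
We split $A$ into $a$ layers and place the same number $q$ of points in each. This leaves a linear system $U_l\subset V^*$ in the $l$-th layer. The remaining points approach the elliptic curve. There all the $U_l$ have the same limit $H^0(\cP)$, and Proposition \ref{tensor} applies.
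\end{remark}

Small values of $s$ need no degeneration.

\begin{lemma}\label{small}
If $X$ is balanced and $s\le a$, then \eqref{goal} holds.
\end{lemma}

\begin{proof}
Take distinct basis vectors of $A$ as the first components of the points. Then $s$ of the layers carry one tangent space and $s-1$ general points of $Y$, and the others carry $s$ general points. If $s\le N-\alpha$, all conditions are independent. Otherwise $s=a=N-\alpha+1$, and no nonzero form survives in any layer.
\end{proof}

\begin{theorem}\label{systems}
If $r\ge11$, $a\ge3$ and $X$ is balanced, then \eqref{goal} holds for every $s$.
\end{theorem}

\begin{proof}
Independence passes to fewer points, and $H_s=0$ passes to more points. So we may assume that $s$ is $\lfloor aN/e\rfloor$ or $\lceil aN/e\rceil$. By Lemma \ref{small} we may also assume $s>a$.

\smallskip
\textsc{Step 1: the numbers.} Put
\[
q=\max\Big\{0,\Big\lceil\frac{N-s}{\alpha}\Big\rceil-\mu\Big\},\qquad t=s-aq,\qquad D=N-qe .
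\]
Then $D-t=N-s-q\alpha\le\alpha\mu$ and $aD-te=aN-se$.

If $q=0$, then $D=N>D_0$ and $t=s>2^r/(r+1)-1$. If $q>0$, the inequality $s>aN/e-1$ gives
\[
q+\mu\le\frac{N-s+\alpha-1}{\alpha}<\frac Ne+1 .
\]
Hence $D>(\mu-1)e\ge D_0$ by \eqref{surplus}, and $t>(\mu-1)a-1$. In both cases
\[
K:=D-D_0+1\ge2,\qquad t>a,\qquad t>r+1\ge\alpha/a+1 .
\]

\smallskip
\textsc{Step 2: the layers.} Give $aq$ of the points basis vectors of $A$ as first components, using each vector $q$ times, and keep their second components general. The annihilator of their tangent spaces is $U_1\oplus\dots\oplus U_a$. Here $U_l\subset V^*$ consists of the forms that are singular at $q$ general points of $Y$ and vanish at $(a-1)q$ others. Thus $\dim U_l\ge D$.

Choose $\iota$, $P$ and $\gamma$ as in Lemma \ref{germ}. For the $q$ points of one layer, the space $W$ of that lemma has dimension $K-1+(a-1)q$. The germ imposes $K-1$ conditions on it, and the other $(a-1)q$ points reduce it to zero. So the functionals given by $T_\Gamma$ and by the coefficients of orders $2,\dots,K$ on $\gamma$ are jointly injective on $U_l$. There are at most $D_0+K-1=D$ independent ones. Hence $\dim U_l=D$, and every $U_l$ satisfies the hypothesis of Lemma \ref{limit}.

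\smallskip
\textsc{Step 3: the limit.} Place the remaining $t$ points at $(x_i,\Phi_\eta(z_i,\nu_i))$, with general $x_i$, $z_i$ and $\nu_i$. Write their conditions on $\bigoplus U_l$ in the coordinates $(z,\nu)$ and the bases of Lemma \ref{limit}. The resulting matrix is holomorphic at $\eta=0$, where it acts on $A^*\otimes H^0(\cP)$.

Near $z_i$, identify $\cP$ with $\cO\oplus\cO^{\alpha-1}$ by
\[
(g,\psi)\longmapsto(g+\psi\cdot\nu_i,\ \psi).
\]
Write an element of $A^*\otimes\cP$ accordingly as $(h_0,h_1)$. The limit conditions at the $i$-th point are
\[
h_0(z_i)=0,\qquad\langle x_i,h_1(z_i)\rangle=0,\qquad\langle x_i,h_0'(z_i)\rangle=0 .
\]
Choose a basis of $A$ beginning with $x_i$, and let $\mathfrak m$ be the ideal of $z_i$. These conditions define the subsheaf
\[
(\mathfrak m\oplus\cO^{a-1})\otimes(\mathfrak m\oplus\cO^{\alpha-1}).
\]
So the kernel at $\eta=0$ is $H^0(\cE\otimes\cG)$, with $\cE$ and $\cG$ as in Proposition \ref{tensor}. By Step 1 its dimension is $\max\{0,aN-se\}$. Semicontinuity gives \eqref{goal}.
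\end{proof}

\begin{theorem}\label{main}
A Segre variety with at least twelve factors is defective if and only if it is unbalanced. In the balanced case the rank of a general tensor is
\[
\left\lceil\frac{n_0\cdots n_r}{1+\sum_{i=0}^r(n_i-1)}\right\rceil .
\]
\end{theorem}

\begin{proof}
If $X$ is unbalanced, then \eqref{expected} fails for $N-\alpha<s<\min\{a,N\}$, by \cite{CGG08,AOP}. If $a=2$, then $X$ is a product of at least five lines, which is not defective by \cite{CGG11}. In all other cases, Theorem \ref{systems} and Terracini's Lemma give \eqref{expected} for every $s$. The rank of a general tensor is the least $s$ for which $\sigma_s(X)$ fills the ambient space.
\end{proof}

\begin{thebibliography}{ABGO24}

\bibitem[ABGO24]{ABGO} H. Abo, M. C. Brambilla, F. Galuppi and A. Oneto. Non-defectivity of Segre--Veronese varieties. \emph{Proc. Amer. Math. Soc. Ser. B} 11, 2024.

\bibitem[\AA dl87]{Adl} B. \AA dlandsvik. Joins and higher secant varieties. \emph{Math. Scand.} 61:213--222, 1987.

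\bibitem[AH95]{AH} J. Alexander and A. Hirschowitz. Polynomial interpolation in several variables. \emph{J. Algebraic Geom.} 4:201--222, 1995.

\bibitem[AOP09]{AOP} H. Abo, G. Ottaviani and C. Peterson. Induction for secant varieties of Segre varieties. \emph{Trans. Amer. Math. Soc.} 361:767--792, 2009.

\bibitem[Ati57]{Ati} M. F. Atiyah. Vector bundles over an elliptic curve. \emph{Proc. London Math. Soc.} (3) 7:414--452, 1957.

\bibitem[BC23]{BC} A. Taveira Blomenhofer and A. Casarotti. Nondefectivity of invariant secant varieties. arXiv:2312.12335, 2023.

\bibitem[CGG02]{CGG02} M. V. Catalisano, A. V. Geramita and A. Gimigliano. Ranks of tensors, secant varieties of Segre varieties and fat points. \emph{Linear Algebra Appl.} 355:263--285, 2002.

\bibitem[CGG08]{CGG08} M. V. Catalisano, A. V. Geramita and A. Gimigliano. On the ideals of secant varieties to certain rational varieties. \emph{J. Algebra} 319:1913--1931, 2008.

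\bibitem[CGG11]{CGG11} M. V. Catalisano, A. V. Geramita and A. Gimigliano. Secant varieties of $\PP^1\times\dots\times\PP^1$ ($n$-times) are not defective for $n\ge5$. \emph{J. Algebraic Geom.} 20:295--327, 2011.

\bibitem[COV14]{COV} L. Chiantini, G. Ottaviani and N. Vannieuwenhoven. An algorithm for generic and low-rank specific identifiability of complex tensors. \emph{SIAM J. Matrix Anal. Appl.} 35:1265--1287, 2014.

\bibitem[Dra08]{Dra} J. Draisma. A tropical approach to secant dimensions. \emph{J. Pure Appl. Algebra} 212:349--363, 2008.

\bibitem[Lic85]{Lic} T. Lickteig. Typical tensorial rank. \emph{Linear Algebra Appl.} 69:95--120, 1985.

\bibitem[Mum70]{Mum} D. Mumford. Varieties defined by quadratic equations. In \emph{Questions on Algebraic Varieties}, pages 29--100. Cremonese, 1970.

\bibitem[Ope26]{OAI} OpenAI. Nagata's conjecture for plane curves. Preprint, github.com/openai/math, 2026.

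\bibitem[Str83]{Str} V. Strassen. Rank and optimal computation of generic tensors. \emph{Linear Algebra Appl.} 52/53:645--685, 1983.

\bibitem[Ter11]{Ter} A. Terracini. Sulle $V_k$ per cui la variet\`a degli $S_h$ $(h+1)$-seganti ha dimensione minore dell'ordinario. \emph{Rend. Circ. Mat. Palermo} 31:392--396, 1911.

\bibitem[Tu93]{Tu} L. W. Tu. Semistable bundles over an elliptic curve. \emph{Adv. Math.} 98:1--26, 1993.

\end{thebibliography}
\end{document}
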